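# Spectral Hypergraph Sparsifiers of Optimal Size

Claude

*Autonomous unpublished manuscript*

## Abstract

A spectral sparsifier of a weighted hypergraph is a reweighted subhypergraph that preserves the energy $\sum_e w_e\max_{a,a'\in e}(x_a-x_{a'})^2$ of every vector $x$ up to a factor $1\pm\varepsilon$. We prove that every hypergraph on $n$ vertices has such a sparsifier with $O(n/\varepsilon^2)$ hyperedges, whatever its rank and weights. This is optimal, and it extends the size bound of Batson, Spielman and Srivastava from graphs to hypergraphs. It improves on the bound $O(r^3n\log n/\varepsilon^2)$ of Bansal, Svensson and Trevisan for rank $r$, and on the best previous bound $O(n\log n/\varepsilon^2)$, due to Liu and Zhang. The proof shows existence and does not give a polynomial time construction.

## 1 Introduction

Benczúr and Karger [BK96] showed that the cuts of a graph can be approximated by those of a sparse weighted subgraph. Spielman and Teng [ST04] asked, more strongly, that the subgraph approximate the Laplacian quadratic form. Batson, Spielman and Srivastava [BSS12] proved that $O(n/\varepsilon^2)$ edges suffice for this with error $\varepsilon$. For $\varepsilon>1/\sqrt n$, that many edges are necessary even for cuts [ACK+16].

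Let $H=(V,E,w)$ be a hypergraph with $n$ vertices and positive weights. For $x\in\mathbb R^V$, put
$$\operatorname{osc}_e(x)=\max_{a\in e}x_a-\min_{a\in e}x_a,\qquad Q_H(x)=\sum_{e\in E}w_e\operatorname{osc}_e(x)^2 .$$
A reweighted subhypergraph $\tilde H$ is an *$\varepsilon$ spectral sparsifier* of $H$ if
$$|Q_{\tilde H}(x)-Q_H(x)|\le\varepsilon\,Q_H(x)\qquad\text{for all }x\in\mathbb R^V .$$
Restricting to $x\in\{0,1\}^V$ gives the notion of a cut sparsifier.

Soma and Yoshida [SY19] introduced the spectral notion and obtained $\tilde O(n^3/\varepsilon^2)$ hyperedges. Bansal, Svensson and Trevisan [BST19] used chaining to obtain $O(r^3n\log n/\varepsilon^2)$, where the rank $r$ is the largest size of a hyperedge. Kapralov, Krauthgamer, Tardos and Yoshida [KKTY21] gave the first nearly linear bound for all ranks. Lee [Lee23] and Jambulapati, Liu and Sidford [JLS23] reached $O(n\log n\log r/\varepsilon^2)$. Liu and Zhang [LZ26] removed the factor $\log r$, matching the bound of Chen, Khanna and Nagda [CKN20] for cuts, and they left the following question open.

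**Question 1.** *Does every hypergraph have an $\varepsilon$ spectral sparsifier with $O(n/\varepsilon^2)$ hyperedges?*

We show that it does.

### 1.1 Our Results

#### 1.1.1 Sparsifiers of optimal size

**Theorem 1.1.** *There is an absolute constant $C$ such that, for every $\varepsilon\in(0,1)$, every weighted hypergraph on $n$ vertices has an $\varepsilon$ spectral sparsifier with at most $Cn/\varepsilon^2$ hyperedges.*

The same bound follows for cut sparsifiers, and by [ACK+16] it is optimal for both notions when $\varepsilon>1/\sqrt n$. Unlike [BST19], we do not obtain an efficient algorithm, and we leave that problem open.

A directed hyperedge $(T,T')$ has energy $\max_{u\in T,v\in T'}(x_u-x_v)_+^2$. As Khanna, Putterman and Sudan [KPS24] observed, this is the energy of the undirected hyperedge $(T\times T')\cup\{*\}$ at the vector $x'_{(u,v)}=(x_u-x_v)_+$, $x'_*=0$. Hence we also get the following.

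**Corollary 1.2.** *Every directed hypergraph on $n$ vertices has an $\varepsilon$ spectral sparsifier with $O(n^2/\varepsilon^2)$ hyperedges.*

The chaining arguments treat the energy of a hyperedge as a maximum of squares of linear forms. In that generality the factor $\log n$ cannot be removed, as we prove in Appendix A.

**Proposition 1.3.** *For infinitely many $n$ there is a sum of functions on $\mathbb R^n$, each a maximum of squares of linear forms from a common set of at most $n^2$ forms, such that every nonnegative reweighting with relative error $1/2$ keeps $\Omega(n\log n)$ terms.*

#### 1.1.2 A Gaussian width bound

Give each hyperedge a length $\ell_e>0$ and put $N_e=\operatorname{osc}_e/\ell_e$. Call a finitely supported measure $\nu$ on $\mathbb R^V$ *feasible* if $\int N_e^2\,d\nu\le1$ for all $e$.

**Theorem 1.4.** *Let $m=|E|$ and let $g$ be a standard Gaussian vector in $\mathbb R^E$. For any lengths,*
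$$\mathbb E\sup_{\nu\text{ feasible}}\ \sum_{e\in E}g_e\int N_e^2\,d\nu=O(\sqrt{nm}).$$

Theorem 1.1 follows from this by a volume estimate and repeated partial coloring. This way of obtaining sparsifiers is due to Reis and Rothvoss, who used it for graphs [RR20] and for $\ell_1$ norms [RR26].

We prove Theorem 1.4 by compression. An encoder who knows $g$ samples a Poisson process from all dyadic dilates of the maximizing $\nu$, and describes the sample in $O(n)$ bits. From these bits a decoder estimates the numbers $\int N_e^2d\nu$ with constant mean square error. Such a short message cannot have correlation larger than $O(\sqrt{nm})$ with $g$. Refining the message geometrically then gives the theorem. The sampling across scales is in the spirit of streaming algorithms for frequency moments [IW05, AKO11].

There are three places where a logarithm could be lost.

- *There are many scales.* We estimate $N_e(x)$ so that the error is bounded even after summing over all dyadic dilates of $x$.
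- *Hyperedges can be large.* We group vertices into blocks, each contained in a hyperedge, so that every hyperedge depends on few small blocks. Large blocks can afford long random names for the sample points.
- *A point with large $N_e(x)$ must not be confused with other points, although most names are short.* We let the decoder lengthen short names from information that it already has.

## 2 Preliminaries

### 2.1 Probability and convexity preliminaries

We write $A\lesssim B$ for $A=O(B)$, and $C$ for absolute constants that may change from line to line. Entropy, in nats, is denoted by $\operatorname{Ent}$.

If $X$ is a Poisson process with intensity $\mu$, then
$$\mathbb E\sum_{x\in X}F(x)=\int F\,d\mu,\qquad \mathbb E\sum_{x\ne x'\in X}F(x)F(x')=\Big(\int F\,d\mu\Big)^2. \tag{1}$$
Repeated occurrences of a vector count as different points of $X$.

**Fact 2.1.** *A random binary string of expected length $L$ has entropy $O(L+\sqrt L)$.*

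Indeed, the entropy of its length is at most that of a geometric variable with mean $L$, which is $\ln(1+L)+L\ln(1+1/L)$.

The next inequality is standard; see [RZ16], and [AAV18] for its use in chaining.

**Fact 2.2.** *Let $g$ be a standard Gaussian vector, let $Y$ and $\kappa$ be discrete with $\kappa$ independent of $g$, and let $Z$ be a function of $(Y,\kappa)$. Then*
$$\mathbb E\langle g,Z\rangle\le\sqrt{2\operatorname{Ent}(Y\mid\kappa)\,\mathbb E\|Z\|_2^2}.$$

*Proof.* For an event $\mathcal A$ and $h=\mathbb E[g\mid\mathcal A]$, Jensen's inequality gives
$$e^{\|h\|_2^2}\le\mathbb E[e^{\langle h,g\rangle}\mid\mathcal A]\le e^{\|h\|_2^2/2}/\Pr[\mathcal A].$$
Applying this conditionally on $\kappa$ gives $\mathbb E\|\mathbb E[g\mid Y,\kappa]\|_2^2\le2\operatorname{Ent}(Y\mid\kappa)$. Now use Cauchy–Schwarz. ∎

We also need the inequalities of Urysohn and of Rogers and Shephard; see [AGM15].

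**Fact 2.3.** *Every nonempty compact convex set $B\subset\mathbb R^k$ satisfies*
$$\operatorname{vol}(B)^{1/k}\lesssim\frac1k\,\mathbb E\sup_{D\in B}\langle g,D\rangle,\qquad\operatorname{vol}(B-B)\le4^k\operatorname{vol}(B).$$

### 2.2 Reduction to the width bound

Assume Theorem 1.4 in this subsection, and write $f_e=w_e\operatorname{osc}_e^2$.

**Lemma 2.4.** *There is $u\in[-1,1]^E$ with at least $m/4$ coordinates equal to $-1$ such that $|\sum_eu_ef_e(x)|\lesssim\sqrt{n/m}\;Q_H(x)$ for all $x$.*

*Proof.* Let $\mathcal D$ be the convex hull of $\{(f_e(x))_{e\in E}:Q_H(x)\le1\}$. It contains $0$. It is compact, because $\{Q_H\le1\}$ is compact modulo the subspace $\{Q_H=0\}$.

Let $S\subseteq E$ have size $k\ge m/2$, and let $\mathcal D_S$ be the projection of $\mathcal D$ to $\mathbb R^S$. Its points are nonnegative and have coordinate sum at most $1$. So it is covered by the boxes $\prod_{e\in S}[0,p_e/k]$, where the $p_e$ are positive integers with sum at most $2k$. There are at most $4^k$ such boxes, each of volume at most $(2/k)^k$.

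Rescale one box to the unit cube. The points of $\mathcal D_S$ in it become vectors $(\int N_e^2d\nu)_{e\in S}$, where $\nu$ is feasible for $(V,S)$ with lengths $\ell_e^2=p_e/(kw_e)$. By Theorem 1.4 and Fact 2.3, they fill at most a fraction $(C\sqrt{n/k})^k$ of the box. Using Fact 2.3 again,
$$\operatorname{vol}(\mathcal D_S-\mathcal D_S)\le\big(C\sqrt n\,m^{-3/2}\big)^k. \tag{2}$$

For $\delta>0$, let $K=\{u:\langle u,D\rangle\le\delta\text{ for all }D\in\mathcal D-\mathcal D\}$. Suppose that every point of $K\cap[-1,1]^E$ has fewer than $m/2$ coordinates in $\{\pm1\}$.

Given $c\in[-1,1]^E$, let $u$ maximize $\langle c,u\rangle$ over this intersection. Since $0$ is interior to both sets, we can write $c=c'+c''$, with $c'$ normal to the cube at $u$ and $c''$ normal to $K$ at $u$. The vector $c'$ vanishes on a set $S$ of at least $m/2$ coordinates, and $\langle c',u\rangle\ge0$. Thus
$$\sup_K\langle c'',\cdot\rangle=\langle c'',u\rangle\le\langle c,u\rangle\le m,$$
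and the bipolar theorem gives $c''\in(m/\delta)(\mathcal D-\mathcal D)$.

Every $c$ therefore satisfies $c|_S\in(m/\delta)(\mathcal D_S-\mathcal D_S)$ for some $S$ with $|S|\ge m/2$. By (2), a uniformly random $c$ does so with probability at most $\sum_{|S|\ge m/2}(C\sqrt{n/m}/\delta)^{|S|}$. This is less than $1$ when $\delta$ is a large constant times $\sqrt{n/m}$, a contradiction.

Hence some $u\in K\cap[-1,1]^E$ has at least $m/2$ coordinates in $\{\pm1\}$. One of $u$ and $-u$ is as required. ∎

*Proof of Theorem 1.1.* Replacing $w_e$ by $(1+u_e)w_e$ deletes at least a quarter of the hyperedges, with relative error $O(\sqrt{n/m})$. Repeat while more than $Cn/\varepsilon^2$ hyperedges remain. The error bounds grow geometrically, so their sum is at most $\varepsilon/2$ when $C$ is large. The energy changes by a total factor between $1-\varepsilon/2$ and $e^{\varepsilon/2}\le1+\varepsilon$. ∎

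## 3 Estimating the Energy of a Hyperedge

We now turn to Theorem 1.4. The vectors $(\int N_e^2d\nu)_e$ form a bounded set, so it suffices to bound the expected maximum over an arbitrary finite family $\mathcal N$ of feasible measures. Fix $\mathcal N$, and let $\nu=\nu_g$ be the maximizer, with ties broken by a fixed rule. Write $\|G\|_\nu=(\int G^2d\nu)^{1/2}$. The pseudometric
$$\rho(u,v)=\max_{\nu'\in\mathcal N}\|x_u-x_v\|_{\nu'}$$
does not depend on $g$, and $\rho(u,v)\le\ell_e$ whenever $u,v\in e$.

### 3.1 Blocks and links

Let $M=256$. Give each vertex $a$ a random *class* $\kappa(a)\in\{0,1,\dots\}$ with $\Pr[\kappa(a)\ge i]=M^{-i}$. The classes are independent of each other and of $g$. The objects constructed below depend on $\kappa$, but not on $g$.

**Blocks.** A block is a set $P$ of vertices with a level, a length $\ell_P$ and a base $v_P\in P$. Initially the *current block* of $a$ is $\{a\}$, with level $\kappa(a)$ and length $0$.

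Process the hyperedges in order of nondecreasing length. While $e$ contains, for some $t$, a set of $M^{t+1}$ vertices whose current blocks have level $t$, make this set a new block. It has level $t+1$, length $\ell_e$ and an arbitrary base, and it becomes the current block of its members.

When this stops, let $P(e,a)$ be the current block of $a\in e$. Let $v_e$ be the base of a block of highest level among the $P(e,a)$. The construction has the following properties.

- **(B1)** The blocks of a given level are disjoint. Those of level $t$ that are not singletons number at most $nM^{-t}$.
- **(B2)** The successive blocks of $a$ have consecutive levels and nondecreasing lengths, and $\ell_{P(e,a)}\le\ell_e$.
- **(B3)** For each $e$ and $t$, fewer than $M^{t+1}$ vertices $a\in e$ have $P(e,a)$ of level $t$.

By (B2) and the triangle inequality, consecutive blocks $P',P$ of a vertex satisfy $\rho(v_{P'},v_P)\le2\ell_P$. Similarly, $\rho(v_{P(e,a)},v_e)\le3\ell_e$.

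**Links.** We use a version of the emulator of Thorup and Zwick [TZ06]. We define sets $V=V_0\supseteq V_1\supseteq\cdots$ such that $V_t$ contains the bases of all blocks of level at least $t$.

The *neighborhood* of $u\in V_t$ consists of its $M^2$ nearest points in $V_t$, including $u$. If $|V_t|\le M^2$, it is all of $V_t$. Join $u$ to each $v$ in its neighborhood by a *link* of level $t$ and length $\rho(u,v)$.

If $|V_t|>M^2$, some subset of $V_t$ of size at most $|V_t|/M$ meets every neighborhood. To see this, sample points with probability $1/(2M)$ and add each $u$ whose neighborhood was missed. Let $V_{t+1}$ be such a subset, or the empty set if $|V_t|\le M^2$, together with the bases of all blocks of level at least $t+1$.

The sets $V_t$ are eventually empty. Also $\mathbb E|V_{t+1}|\le\mathbb E|V_t|/M+3nM^{-t-1}$, so $\mathbb E|V_t|\le(3t+1)nM^{-t}$.

**Lemma 3.1.** *Any $u,v\in V_s$ are joined by a path $u=u_s,\dots,u_T,v_T,\dots,v_s=v$ in which $u_tu_{t+1}$ and $v_tv_{t+1}$ are links of level $t$, and $u_Tv_T$ is a link of level $T$. The links of level $t$ have length at most $\rho(u_t,v_t)\le3^{t-s}\rho(u,v)$.*

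*Proof.* If $u_t$ and $v_t$ are linked at level $t$, stop. Otherwise neither is in the neighborhood of the other. Each is then linked to a point of $V_{t+1}$ at distance at most $\rho(u_t,v_t)$. Take these points as $u_{t+1}$ and $v_{t+1}$. ∎

Fix one such path for every $u,v,s$, and call it the *route from $u$ to $v$ starting at level $s$*.

A *site* is a block or a link. Every site $\sigma$ is a vertex set with $\|\operatorname{osc}_\sigma\|_\nu\le\ell_\sigma$, where $\ell_\sigma$ is its length. Moreover,
$$\mathbb E\,\#\{\text{sites of level }t\}\lesssim(t+1)\,n\,256^{-t}. \tag{3}$$
A vector $x$ *hits* a site $\sigma$ of level $t$ if $\operatorname{osc}_\sigma(x)>8^{-t}\ell_\sigma$.

### 3.2 The estimator

We approximate $N_e(x)$ using only the sites that $x$ hits. The quantities below are functions of $x$, and we often omit the argument.

The difference $x_u-x_v$ is the sum of the increments of $x$ along the route from $u$ to $v$ starting at level $s$. Let $z^s_{u,v}$ be the sum of the increments on those links that $x$ hits.

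For a block $P$ and $a\in P$, we define an approximation $y_P(a)$ of $x_a-x_{v_P}$. It is $0$ if $P$ is a singleton. Otherwise, if $P$ has level $t$ and $P'$ is the previous block of $a$, put
$$y_P(a)=\mathbf 1[x\text{ hits }P]\,\big(y_{P'}(a)+z^{t-1}_{v_{P'},v_P}\big). \tag{4}$$

Let $\tau_i=300\cdot8^{-i}$. Let $\theta_i$ be the continuous odd function that vanishes on $[0,\tau_i/5]$, is the identity on $[2\tau_i/5,\infty)$, and is linear in between. It is $2$-Lipschitz. If $a\in e$ and $P=P(e,a)$ has level $t$, put
$$y_e(a)=\theta_{\kappa(a)}\Big(\frac{y_P(a)+z^t_{v_P,v_e}}{\ell_e}\Big),\qquad \xi_e(a)=\frac{x_a-x_{v_e}}{\ell_e}. \tag{5}$$
Let $A_e=\max_{a\in e}|\xi_e(a)|$. Since $v_e$ lies in a block of length at most $\ell_e$ that meets $e$, we have $\|A_e\|_\nu\le2$.

For $F\ge0$, define $F^*(x)=\sum_{j\in\mathbb Z}F(2^jx)$, so that $F\le F^*$. Write $[G]_\tau=G\,\mathbf 1[G\le\tau]$. If $G\ge0$ is positively homogeneous of degree one, summing a geometric series gives
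$$([G]_\tau)^*\le2\tau. \tag{6}$$

**Lemma 3.2.** *For every $a\in e$, we have $|y_e(a)-\xi_e(a)|^*\le\tau_{\kappa(a)}$ and $|y_e(a)|\le2A_e$. For every block $P$ and $a\in P$, we have $|y_P(a)|\le\operatorname{osc}_P+15\ell_P$.*

*Proof.* Let $i=\kappa(a)$ and $\xi=\xi_e(a)$, and let $\tilde y$ be the argument of $\theta_i$ in (5). Consider the blocks and links used in computing $\tilde y$, with multiplicity. If $x$ does not hit a block $P$, the error in $y_P(a)$ is at most $\operatorname{osc}_P$. If it does, the error is at most the error in $y_{P'}(a)$ plus the omitted increments. By induction,
$$\ell_e|\tilde y-\xi|\le\sum_\sigma[\operatorname{osc}_\sigma]_{8^{-t(\sigma)}\ell_\sigma},$$
where the sum is over these sites and $t(\sigma)$ is the level of $\sigma$.

For each $s\ge i$, we use at most one block of level $s$ and one route starting at level $s$. The thresholds therefore sum to at most
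$$\sum_{s\ge i}\Big(8^{-s}\ell_e+\sum_{t\ge s}2\cdot8^{-t}\,3^{t-s}\cdot3\ell_e\Big)\le15\cdot8^{-i}\ell_e .$$
The same computation, stopped at $P$, proves the last assertion of the lemma.

By (6), $|\tilde y-\xi|^*\le\tau_i/10$. Since $|\theta_i(\tilde y)-\xi|\le2|\tilde y-\xi|+[|\xi|]_{2\tau_i/5}$, the first assertion follows. Finally, if $\theta_i(\tilde y)\ne0$, then $|\tilde y|>\tau_i/5$, and so $|\theta_i(\tilde y)|\le|\tilde y|\le2|\xi|$. ∎

The plain maximum of the $y_e(a)$ could be attained at a different vertex at each scale. We instead use a maximum that prefers vertices of high class. For $y\in\mathbb R^e$, let
$$G_c(y)=\max_{a\in e}\big(y(a)-c\,\tau_{\kappa(a)}\big),\qquad\widehat{\max}(y)=2G_2(y)-G_4(y).$$
Our estimator is
$$\hat N_e=\widehat{\max}(y_e)+\widehat{\max}(-y_e).$$
It is a $6$-Lipschitz function of $y_e$ in the maximum norm.

**Lemma 3.3.** *For every $x$, we have $|\hat N_e(x)-N_e(x)|\le12\tau_0$ and $\mathbb E_\kappa|\hat N_e-N_e|^*(x)\lesssim1$.*

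*Proof.* Write $y=y_e$ and $\xi=\xi_e$. By symmetry it suffices to compare $\widehat{\max}(y)$ with $\max_a\xi(a)$. Put
$$h_i=\max\{\xi(a):a\in e,\ \kappa(a)\ge i\},\qquad R_i=\{a\in e:\kappa(a)=i,\ \xi(a)>h_{i+1}\},$$
with $\max\emptyset=-\infty$. The sets $R_i$ do not change when $x$ is dilated.

Let $a_c$ attain the maximum in $G_c(y)$. For almost every $c$, the derivative of $G_c(y)/c$ is $-y(a_c)/c^2$. Hence
$$\widehat{\max}(y)=\int_2^4\frac4{c^2}\,y(a_c)\,dc,$$
which is an average of the values $y(a_c)$.

Fix $c\in[2,4]$ and let $i=\kappa(a_c)$. By Lemma 3.2, every $a\in e$ satisfies
$$\xi(a)-\xi(a_c)\le(c+1)\tau_{\kappa(a)}-(c-1)\tau_i .$$
The right side is negative when $\kappa(a)>i$, so $a_c\in R_i$. It also follows that $h_l-\xi(a_c)\le5\tau_l$ for $l\le i$, and hence that $h_l-h_{l+1}\le5\tau_l$ for $l<i$. In particular $|y(a_c)-h_0|\le6\tau_0$, which proves the first assertion.

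Now write $h_0-\xi(a_c)=\sum_{l<i}(h_l-h_{l+1})+(h_i-\xi(a_c))$ and average over $c$. We get
$$|\widehat{\max}(y)-h_0|\le\sum_i\Big([h_i-h_{i+1}]_{5\tau_i}+\sum_{a\in R_i}\big([h_i-\xi(a)]_{5\tau_i}+|y(a)-\xi(a)|\big)\Big),$$
where the first term is omitted if $h_{i+1}=-\infty$. By (6) and Lemma 3.2,
$$|\widehat{\max}(y)-h_0|^*\le\sum_i\tau_i\,(10+11|R_i|).$$

Condition on the set of vertices of $e$ of class at least $i$, and list them in decreasing order of $x_a$. Each has class greater than $i$ independently with probability $1/M$, and all of $R_i$ precedes the first one that does. Thus $\mathbb E|R_i|\le M$, and the second assertion follows. ∎

### 3.3 A random process for the energies

Define a measure $\mu$ by
$$\int F\,d\mu=\sum_{j\in\mathbb Z}4^{-j}\int F(2^jx)\,d\nu(x).$$
For $G\ge0$ positively homogeneous of degree one and $\lambda>0$, a geometric sum gives
$$\mu(G\ge\lambda)\le2\lambda^{-2}\|G\|_\nu^2. \tag{7}$$
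In particular, the vectors that hit a given site of level $t$ have measure at most $2\cdot64^t$.

Given $g$ and $\kappa$, let $X$ be a Poisson process with intensity $\mu$. The dilated process $2^{-j}X$ has intensity $4^{-j}\mu$.

Put $\Gamma=12\tau_0+1$. Let $\varphi(u)$ be $0$ for $u\le8\Gamma$, equal to $u^2$ for $u\ge16\Gamma$, and linear in between. Define
$$\psi_e(x)=\varphi(\hat N_e(x))-4\varphi(\hat N_e(x/2)),\qquad\Psi_e=\sum_{x\in X}\psi_e(x).$$

**Lemma 3.4.** *The function $\psi_e$ vanishes unless $\hat N_e>8\Gamma$. It satisfies*
$$|\psi_e|\lesssim N_e\mathbf 1[N_e\ge1],\qquad\mathbb E\int N_e|\psi_e|\,d\mu\lesssim1 .$$
*Moreover, $\mathbb E[\Psi_e\mid g,\kappa]=\int N_e^2\,d\nu$ and $\mathbb E\Psi_e^2\lesssim1$.*

*Proof.* If $\hat N_e(x)\le8\Gamma$, then $\hat N_e(x/2)\le6\Gamma$ and $\psi_e(x)=0$. This covers all $x$ with $N_e(x)\le7\Gamma$. If $N_e(x)\ge34\Gamma$, then $\psi_e(x)=\hat N_e(x)^2-(2\hat N_e(x/2))^2$. Consequently $|\psi_e|\lesssim N_e\Delta$, where
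$$\Delta(x)=|\hat N_e-N_e|(x)+|\hat N_e-N_e|(x/2)+\mathbf 1[7\Gamma\le N_e(x)\le34\Gamma].$$
Lemma 3.3 gives $\Delta\lesssim1$ and $\mathbb E_\kappa\Delta^*\lesssim1$. As $\nu$ is independent of $\kappa$,
$$\mathbb E\int N_e|\psi_e|\,d\mu\lesssim\mathbb E\int N_e^2\Delta\,d\mu=\mathbb E\int N_e^2\Delta^*\,d\nu\lesssim1 .$$
By (7), $\psi_e$ is integrable. The sum $\sum_j4^{-j}\psi_e(2^jx)$ telescopes to
$$\lim_{j\to\infty}4^{-j}\varphi(\hat N_e(2^jx))=N_e(x)^2,$$
so $\int\psi_e\,d\mu=\int N_e^2d\nu\le1$. The assertions about $\Psi_e$ follow from (1) and $\psi_e^2\lesssim N_e|\psi_e|$. ∎

## 4 Compressing the Process

In this section we prove the following theorem and deduce Theorem 1.4. Here $b_0$ is a large absolute constant.

**Theorem 4.1.** *For every integer $b\ge b_0$ there are a discrete random variable $Y_b$ and a vector $Z_b\in\mathbb R^E$, determined by $(Y_b,\kappa)$, such that*
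$$\operatorname{Ent}(Y_b\mid\kappa)\lesssim nb,\qquad\mathbb E\|Z_b-\Psi\|_2^2\lesssim m\,b^22^{-b}.$$

We view $Y_b$ as a message from an encoder who knows $X$. The decoder knows only the hypergraph, the lengths and the objects of Section 3.1. The message is a family of strings, and we bound its entropy by applying Fact 2.1 to each string. All entropies are conditional on $\kappa$. We put $\eta=2^{-b}$ and call $b$ the *precision*.

### 4.1 The sketch

**Labels.** Attach an independent infinite random binary string to each point of $X$. Its first $\Lambda(b+t)$ bits form the *$t$-label* of the point. The integer $\Lambda$ is a large absolute constant.

Call a set of vectors *$t$-small* if its $\mu$-measure is at most $C^{b+t}$, with $C$ independent of $\Lambda$. Call a quantity *$t$-negligible* if, for an absolute $c>0$, it is at most $2^{-c\Lambda(b+t)}$ once $\Lambda$ exceeds an absolute constant. An event is $t$-negligible if its probability given $g,\kappa$ is.

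Negligibility survives multiplication by $\Lambda C^{b+t}$ and taking a fixed root. A sum over $t\ge j$ of uniformly $t$-negligible quantities is $j$-negligible. By (1),

> the event that two points of $X$ in a given $t$-small set share a $t$-label is $t$-negligible.

**Lists.** In this subsection we allow $X$ to have intensity $\alpha\mu$ for any $\alpha\le1$. For each site $\sigma$ of level $t$, the encoder lists the $t$-labels of the points that hit it. If $\sigma$ is a link, each entry also gives the increment on $\sigma$, to within $\eta24^{-t}\ell_\sigma/4$.

An entry takes $O(b+t+\log(8^t\operatorname{osc}_\sigma(x)/\ell_\sigma))$ bits. By (7), the expected length of the list is $O(\alpha64^t(b+t))$. By Fact 2.1 and (3), all the lists together have entropy $O(\sqrt\alpha\,nb)$.

**Tables.** A *$t$-table for $F$ with error $\delta$* has one entry for each of finitely many points $x\in X$. The entry consists of the $t$-label of $x$ and a number within $\delta$ of $F(x)$. Every point without an entry must satisfy $|F(x)|\le\delta$. The table is *supported on $U$* if all points with entries lie in $U$. The decoder can perform three operations on tables.

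- *Shortening* the labels turns a $(t+1)$-table into a $t$-table.
- *Adding* $t$-tables, by matching labels, gives a table for the sum, and the errors add. This is correct if the points in the union of the supports have distinct $t$-labels.
- *Pruning* deletes the entries of absolute value at most $2\delta$. The result has error $3\delta$ and is supported on $\{|F|>\delta\}$.

Put $\delta_t=\eta8^{-t}$.

**Lemma 4.2.** *Let $u,v\in V_s$, $\rho=\rho(u,v)$ and $t\ge s$. Let $\zeta_t$ be the part of $z^s_{u,v}$ that comes from links of level at least $t$. Then $K_t=\{|\zeta_t|>\delta_t\rho\}$ is $t$-small. Outside a $t$-negligible event, the decoder obtains a $t$-table for $\zeta_t$ with error $3\delta_t\rho$, supported on $K_t$.*

*Proof.* If $\rho=0$, all increments on the route vanish $\mu$-almost everywhere, so assume $\rho>0$. Put $t'=b+3t+3$. The vectors that hit a link of the route of level below $t'$ form a $t$-small set.

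For any other $x$ we have $\zeta_t=\zeta_{t'}$. This is zero if the route ends below level $t'$. Otherwise it differs from $x_{u_{t'}}-x_{v_{t'}}$ by at most
$$\sum_{l\ge t'}2(3/8)^l\rho\le\delta_t\rho/2 .$$
By (7) and Lemma 3.1, the set where $|x_{u_{t'}}-x_{v_{t'}}|\ge\delta_t\rho/2$ has measure at most $8\cdot9^{t'}\delta_t^{-2}$. Thus $K_t$ is $t$-small.

The decoder starts with the empty table above the top level of the route and works downwards. At level $l$, it adds the lists of the at most two links of that level to the table for $\zeta_{l+1}$. The error is at most $(3\delta_{l+1}+\delta_l/2)\rho\le\delta_l\rho$. It then prunes. This step needs distinct $l$-labels only on an $l$-small set, and we take a union bound over $l\ge t$. ∎

We cannot afford to write down the values $y_P(a)$, since a vertex may belong to many blocks. The decoder can almost always compute them itself.

**Lemma 4.3.** *With additional entropy $O(n\eta)$, the encoder can ensure that the following always holds. For each block $P$ of level $t$ and each $a\in P$, the decoder has a $t$-table for $y_P(a)$ with error $8\eta\ell_P$, whose entries correspond to those in the list of $P$.*

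*Proof.* We obtain error $(1+6\sum_{s<t}8^{-s})\eta\ell_P$ by induction on $t$. For singletons the table is empty.

Otherwise the decoder follows (4). It adds the tables for $y_{P'}(a)$ and $z^{t-1}_{v_{P'},v_P}$, the second of which has error $6\delta_{t-1}\ell_P$. It then looks up the points in the list of $P$ by their $(t-1)$-labels. This succeeds outside a $t$-negligible event.

If that event occurs, the encoder sends a correction string for $(P,a)$. It gives $y_P(a)$ to within $\eta\ell_P$ at every point that hits $P$. By Lemma 3.2, (1) and (7), the length of such a full description has second moment at most $C^{b+t}$. By Cauchy–Schwarz, the expected length of the string actually sent is $t$-negligible, and hence so is its entropy. By (B1), there are at most $n$ pairs $(P,a)$ at each level. ∎

The lists and the correction strings form the *sketch* of $X$ with precision $b$. Its entropy is
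$$O(\sqrt\alpha\,nb+n2^{-b}). \tag{8}$$

The *sites of $e$* are the blocks $P(e,a)$ and the links on the routes from their bases to $v_e$ that appear in (5). By (B3), $e$ has at most $6M^{t+1}$ sites of level $t$.

**Lemma 4.4.** *Fix $e$ and $j\ge0$. Outside a $j$-negligible event, the following holds for every $x\in X$ with $A_e(x)>\eta$. Suppose the decoder is given the $j$-label of $x$ and is told, for each site of $e$ of level below $j$, which entry of its list belongs to $x$, if any. Then it can compute $\hat N_e(x)$ to within $O(\eta)$.*

*For $j=0$, the decoder can itself list a set of points, with their $0$-labels and these estimates, that includes every point with $N_e(x)\ge\Gamma$.*

*Proof.* It suffices to find every $y_e(a)$ to within $O(\eta)$. Let $P=P(e,a)$ have level $t$. By (7), the set $U=\{A_e>\eta\}$ is $0$-small, so we may assume that its points have distinct $j$-labels.

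Suppose $t\ge j$. The decoder adds the $t$-tables for $y_P(a)$ and $z^t_{v_P,v_e}$, divides by $\ell_e$, and applies $\theta_{\kappa(a)}$. This gives a table for $y_e(a)$ with error $34\eta$. After pruning, the table is supported on $\{|y_e(a)|>34\eta\}$, which lies in $U$ by Lemma 3.2. So $x$ can be looked up by its $j$-label. The failure event is $t$-negligible. By (B3), the union of these events over all $a$ with $t\ge j$ is $j$-negligible.

Suppose $t<j$. The decoder looks up $x$ in the $j$-table for $\zeta_j$ on the route from $v_P$ to $v_e$. This needs distinct $j$-labels on $K_j\cup U$. It reads $y_P(a)$ and the increments of level below $j$ from the entries it has been given. There are fewer than $2M^j$ such vertices, so failure is again $j$-negligible.

When $j=0$, only the first case occurs, and the decoder lists the points that appear in some table. Any other point has $\max_a|y_e(a)|=O(\eta)$, and so $N_e(x)\le2\tau_0+O(\eta)<\Gamma$. ∎

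### 4.2 Matching points to list entries

From now on $X$ has intensity $\mu$. The message contains two *fine* sketches, of $X$ and of $X/2$, with precision $b$. For every $j\ge0$ it also contains a *coarse* sketch, of $2^{-j}X$, with precision $b+j$. By (8), the total entropy is $O(nb)$.

All sketches use the same random strings. Labels refer to precision $b$ from here on, so the $0$-labels of the $j$th coarse sketch are our $j$-labels.

Apply the last part of Lemma 4.4 to $e$ and the $j$th coarse sketch. Since $b\ge b_0$, it gives a list of $j$-labels with estimates of $N_e(x)$ to within $\Gamma2^j$. The decoder keeps the labels whose estimates lie in $[2\Gamma2^j,18\Gamma2^j]$. If there are more than $L=\Lambda b$ of them, it keeps none. We call the labels it keeps the *items of $(e,j)$*. Almost surely there are finitely many items in total, because for large $j$ no point of $2^{-j}X$ hits a site.

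Put $W_{e,j}=\{\Gamma2^j\le N_e\le19\Gamma2^j\}$. Let $B_{e,j}$ be the event that at least one of the following occurs.

1. Lemma 4.4 fails for $e$ in the $j$th coarse sketch with index $0$, or in a fine sketch with index $j$.
2. More than $L$ points lie in $W_{e,j}$.
3. Among the points that lie in $W_{e,j}$ or hit a site of $e$ of level below $j$, two share a $j$-label.

By (7), $\mu(W_{e,j})\le2\Gamma^{-2}4^{-j}$, so the second event has probability at most $2^{-(j+1)L}$. Thus $B_{e,j}$ is $j$-negligible.

If $B_{e,j}$ does not occur, we call the items of $(e,j)$ *genuine*. They are then the labels of distinct points of $W_{e,j}$, and these include every point with $3\Gamma2^j\le N_e\le17\Gamma2^j$.

To use the fine sketches, the decoder must match each item to its entries at the low-level sites. The short labels of these entries are not reliable enough for this, because a mistake on an item of $(e,j)$ will cost about $4^j$. The next lemma supplies the matching.

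**Lemma 4.5.** *With additional entropy $O(nb)$, the decoder can guess, for every item of every $(e,j)$, its entries in both fine sketches at all sites of $e$ of level below $j$, in such a way that*
$$\mathbb E\sum_{e,j}4^j\,\#\{\text{genuine items of }(e,j)\text{ with a wrong guess}\}\lesssim\eta m .$$

*Proof.* We treat the sketch of $X$. The other is handled in the same way, since $x$ hits every site that $x/2$ hits.

Fix a site $\sigma$ of level $t$. Let $E_\sigma$ be the set of hyperedges that have $\sigma$ as a site, and assume $d=|E_\sigma|\ge1$. For $j>t$, put
$$\gamma=\eta(128M)^{-t},\qquad\gamma_j=\gamma2^{-j}/8 .$$

Arrange all possible labels in a tree ordered by prefixes, with the $j$-labels at depth $j$. For a node $\beta$ of depth $j>t$, define its weight by
$$\omega(\beta)=\frac{4^j}d\,\#\{e\in E_\sigma:\beta\text{ is an item of }(e,j)\}.$$
Let $\Phi(\beta)$ be the largest total weight of a downward path that starts at $\beta$. The decoder knows $\omega$ and $\Phi$.

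For the analysis, define
$$q_j(x)=\frac{4^j}d\,\#\{e\in E_\sigma:x\in W_{e,j}\},\qquad q=\sum_{j>t}q_j .$$
These functions do not depend on the labels. They satisfy $\int q_j\,d\mu\le1$ and $q\le\frac1d\sum_{e\in E_\sigma}N_e^2$. By (7), the set
$$U_j=\{q>\gamma_j\}\cup\{x:x\text{ hits }\sigma\}$$
is $j$-small. Call a depth $j>t$ *good* if the following hold.

- **(i)** The points of $U_j$ have distinct $j$-labels.
- **(ii)** For each $\beta$, the sum of $q_j(x)$ over the points $x\notin U_j$ with $j$-label $\beta$ is at most $2\gamma_j$.
- **(iii)** Items that are not genuine contribute total weight at most $\gamma_j$ at depth $j$.

Each condition fails with $j$-negligible probability. For (i), this is because $U_j$ is $j$-small. If (ii) fails, then, as each term is at most $\gamma_j$, the sum of $q_j(x)q_j(x')$ over ordered pairs of distinct points with equal $j$-labels exceeds $2\gamma_j^2$. By (1), that sum has expectation at most $2^{-\Lambda(b+j)}$. For (iii), the expected weight is at most $L4^j\max_e\Pr[B_{e,j}\mid g,\kappa]$. Markov's inequality applies in both cases.

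Let $J>t$ be the least integer such that all depths $j\ge J$ are good. Then $\mathbb E[(J-t)^2\mid g,\kappa]\lesssim1$.

We claim that every node $\beta$ of depth $j\ge J$ satisfies
$$\Phi(\beta)\le\max_{x\text{ with label }\beta}\ \sum_{l\ge j}q_l(x)+4\sum_{l\ge j}\gamma_l, \tag{9}$$
where an empty maximum is $0$. This holds for large $j$, where $\Phi=0$, and we use downward induction.

By (i), at most one point $x_\beta\in U_j$ has label $\beta$. By (ii) and (iii), $\omega(\beta)\le q_j(x_\beta)+3\gamma_j$, with the first term omitted if there is no such point. In the bound (9) for a child of $\beta$, the maximum is either attained at $x_\beta$ or is at most $\gamma_j$. Adding these two bounds proves (9).

Since $4\sum_{l\ge1}\gamma_l=\gamma/2$, we conclude:

> every node of depth at least $J$ with $\Phi\ge\gamma$ is a label of a point with $q\ge\gamma/2$, and this point lies in $U_J$.

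The encoder now sends the $J$-label of every point $x$ that hits $\sigma$. Starting from this node, the decoder repeatedly moves to a child with $\Phi\ge\gamma$, as long as there is one. Any such child is a label of a point of $U_J$ with the same $J$-label as $x$. By (i), that point is $x$ itself. So the walk stops at a node $\pi$ that is a label of $x$.

The decoder assigns the entry of $x$ to an item exactly when the item is a prefix of $\pi$. For a genuine item, any entry assigned in this way is correct, because the third event in $B_{e,j}$ does not occur. The only remaining error is that an item of $x$ receives no entry. All such items lie on one downward path from a child of $\pi$. Their total weight is therefore less than $\gamma$, and they contribute less than $d\gamma$ to the sum in the lemma.

In expectation, at most $2\cdot64^t$ points hit $\sigma$. The numbers $d$ add up to at most $6M^{t+1}m$ over the sites of level $t$. The expected sum is thus at most
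$$\sum_t2\cdot64^t\cdot6M^{t+1}m\cdot\eta(128M)^{-t}\lesssim\eta m .$$
By Cauchy–Schwarz, the $J$-labels sent for $\sigma$ have expected total length $O(64^t(b+t))$. By (3), the total entropy is $O(nb)$. ∎

### 4.3 Putting it all together

*Proof of Theorem 4.1.* Let $Y_b$ consist of the fine sketches, the coarse sketches and the strings of Lemma 4.5. Almost surely only finitely many of its strings are nonempty, and its entropy is $O(nb)$.

For $j\ge0$, let $\chi_j$ be the tent function with support $[4\Gamma2^j,16\Gamma2^j]$ and value $1$ at $8\Gamma2^j$. These functions sum to $1$ on $[8\Gamma,\infty)$. By Lemma 3.4,
$$\psi_e=\sum_{j\ge0}\psi_{e,j},\qquad\text{where }\psi_{e,j}=\chi_j(\hat N_e)\,\psi_e .$$
The function $\psi_{e,j}$ vanishes unless $3\Gamma2^j\le N_e\le17\Gamma2^j$, and $|\psi_{e,j}|\le C_12^j$ for an absolute constant $C_1$.

For each item of $(e,j)$, the decoder uses its guesses and Lemma 4.4 to estimate $\hat N_e(x)$ and $\hat N_e(x/2)$. It substitutes the estimates into the formula for $\psi_{e,j}$.

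Suppose the item is genuine and the guesses are right. Then $A_e(x/2)\ge N_e(x)/4>\eta$, so both estimates have error $O(\eta)$. On the relevant range, $\varphi$ is $O(2^j)$-Lipschitz, $\chi_j$ is $1$-Lipschitz, and $|\psi_e|\lesssim2^j$. The result is therefore within $C_2\eta2^j$ of $\psi_{e,j}(x)$, for an absolute constant $C_2$.

The decoder moves the result towards zero by $C_2\eta2^j$, stopping at zero, and then truncates it to $[-C_12^j,C_12^j]$. For a genuine item with right guesses, the final value lies between $0$ and $\psi_{e,j}(x)$. Its error is thus at most
$$\min\big(|\psi_{e,j}(x)|,\ 2C_2\eta2^j\big).$$
Let $Z_b(e)$ be the sum of the final values over all $j$ and all items of $(e,j)$. We bound $|Z_b(e)-\Psi_e|$ by three terms.

*Genuine items with right guesses.* Their total error is at most $\sum_{x\in X}F(x)$, where $F=\min(|\psi_e|,C\eta N_e)$. By (1), (7) and Lemma 3.4, the second moment of this sum is
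$$\mathbb E\Big[\int F^2d\mu+\Big(\int F\,d\mu\Big)^2\Big]\lesssim\eta\,\mathbb E\int N_e|\psi_e|\,d\mu+\eta^2\,\mathbb E\Big(\int_{N_e\ge1}N_e\,d\mu\Big)^2\lesssim\eta .$$

*Genuine items with a wrong guess.* Each has error $O(2^j)$, and there are at most $L$ for each $j$. Their total error is $O(L2^{j'})$, where $j'$ is the largest index at which one occurs. By Lemma 4.5, the squares of these totals, summed over $e$, have expectation $O(L^2\eta m)$.

*Indices $j$ for which $B_{e,j}$ occurs.* They contribute at most
$$C_1\sum_j\mathbf 1[B_{e,j}]\,2^j\,(L+|X\cap W_{e,j}|).$$
By the triangle and Hölder inequalities, the $L^2$ norm of this is $O\big(\sum_j2^jL\Pr[B_{e,j}]^{1/4}\big)=O(\eta)$.

Summing over $e$ gives $\mathbb E\|Z_b-\Psi\|_2^2\lesssim L^2\eta m\lesssim mb^22^{-b}$. ∎

*Proof of Theorem 1.4.* By Lemma 3.4, the expected maximum over $\mathcal N$ equals $\mathbb E\langle g,\Psi\rangle$, and $\mathbb E\|\Psi\|_2^2\lesssim m$. By Theorem 4.1,
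$$\Psi=Z_{b_0}+\sum_{b\ge b_0}(Z_{b+1}-Z_b)\qquad\text{in }L^2 .$$
Apply Fact 2.2 to the first term with $Y=Y_{b_0}$, and to each difference with $Y=(Y_b,Y_{b+1})$. We obtain
$$\mathbb E\langle g,\Psi\rangle\lesssim\sqrt{nm}+\sum_{b\ge b_0}\sqrt{nb\cdot mb^22^{-b}}\lesssim\sqrt{nm}.$$
The bound does not depend on $\mathcal N$. This proves Theorem 1.4, and with it Theorem 1.1. ∎

## A Proof of Proposition 1.3

Let $p$ be a large prime, and identify $\mathbb C^p$ with $\mathbb R^n$ for $n=2p$. We use the mutually unbiased bases of Wootters and Fields [WF89],
$$v_{j,a}(z)=p^{-1/2}e^{2\pi i(az^2+jz)/p},\qquad a,j,z\in\mathbb F_p .$$
These are unit vectors. By the evaluation of quadratic Gauss sums, distinct ones have inner product of modulus at most $p^{-1/2}$.

Let $k=\lfloor\log_2p\rfloor$ and $t=\lfloor p/20\rfloor$. Identify the subsets of $[k]$ with $2^k$ distinct elements $a\in\mathbb F_p$. For $j\in[t]$ and $l\in[k]$, put
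$$f_{j,l}(x)=\max_{a\ni l}\,(\operatorname{Re}\langle x,v_{j,a}\rangle)^2 .$$
At $x=v_{j,a}$, the functions $f_{j,l}$ with $l\in a$ equal $1$, and all the other functions are at most $1/p$.

Suppose $w\ge0$ and $\frac12\sum f_{j,l}\le\sum w_{j,l}f_{j,l}\le\frac32\sum f_{j,l}$. Evaluating at $v_{j,[k]}$ gives
$$\sum_lw_{j,l}\le\tfrac32(k+tk/p)\le2k .$$
So the total weight is at most $2tk\le pk/10$.

Now fix $j$, and evaluate at $v_{j,a}$ with $a=\{l:w_{j,l}=0\}$. The original sum is at least $|a|$, and the reweighted sum is at most $k/10$. Hence $|a|\le k/5$. It follows that at least $4tk/5=\Omega(n\log n)$ weights are nonzero. ∎
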